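\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathcal N}
\newcommand{\dbar}{\bar\partial}
\newcommand{\pf}{\noindent\emph{Proof: }}
\newcommand{\mqed}{\hfill$\blacksquare$\medskip}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Nonlinear steepest descent and the parametric subspace theorem with $\varepsilon=0$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The function field analogues of Schmidt's approximation theorems are known with a loss of $\varepsilon$ in the exponent. The aim of this paper is to remove this loss for any number of algebraic functions, with no assumption on their branch points. First, we obtain the phase functions for a steepest descent analysis from a harmonic map into a space of ultrametric norms. Second, we prove an estimate at the stationary points that is uniform in the large parameter, using rescaling in place of local parametrices. This gives the parametric subspace theorem over complex function fields with a bounded error term. Finally, we deduce that Hermite--Pad\'e approximants of both types to algebraic functions are within a bounded amount of being normal along every ray of multi-indices.
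\end{abstract}

\section{Introduction}

Hermite--Pad\'e approximation is one of the oldest links between complex analysis and number theory. Let $f_1,\ldots,f_m$ be power series that are linearly independent over $\C(z)$. Counting parameters gives polynomials $P_j$ of degree at most $n$, not all zero, such that $\sum P_jf_j$ vanishes at the origin to order at least $mn$. If the $f_j$ are algebraic, the order cannot exceed $(m+\varepsilon)n+C(\varepsilon)$. This is the functional form of the theorems of Roth and Schmidt, due to Uchiyama \cite{U} for $m=2$ and to Ratliff \cite{Ra} in general. Effective and quantitative versions are found in \cite{CC,Os,W,AMRS}.

It is natural to ask: ``can one take $\varepsilon=0$?'' For $m=2$ this is the conjecture of Gonchar and the Chudnovskys, see \cite{AY22} and the remarks in \cite{Z}. Aptekarev and Yattselev \cite{AY15,AY22} confirmed it for branch points in general position. They applied nonlinear steepest descent \cite{DZ} to a $2\times2$ Riemann--Hilbert problem, and general position is what makes explicit local parametrices available. For $m\geq3$ we know of answers only for special systems. Examples are systems with a positivity property, and those whose span is closed under differentiation, where Shidlovskii's lemma applies \cite{Sh}. There is still an $m\times m$ Riemann--Hilbert problem \cite{VGK}, but its stationary points can be arbitrarily degenerate.

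We answer the question affirmatively for every $m$ and all algebraic functions. Our main result is Theorem \ref{main}, the parametric subspace theorem over a complex function field with $\varepsilon=0$. The constant in it is ineffective and depends on the weights. We do not prove uniformity in the weights, which the product form of the subspace theorem would require.

The guiding idea comes from the work of Olver and Trogdon \cite{OT} on the numerical solution of Riemann--Hilbert problems. They observed that estimates uniform in a large parameter $\xi$ do not require knowing a local parametrix. If a stationary point of order $q$ is viewed at the scale $\xi^{-1/q}$, the jump matrices are uniformly smooth, and each such point can be treated separately. We use this scaling to bound a curvature integral instead of a discretization error. One new difficulty is that our jump matrices may have poles at the stationary points. A second steepest descent analysis, with large parameter of order $\log n$, is then needed before the scaling takes effect.

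Several other ideas are borrowed. Twisted heights and their relation to stability come from \cite{FW,ES}. The use of harmonic maps to buildings as WKB phases, and the principle behind Lemma \ref{path}, are due to Katzarkov, Noll, Pandit and Simpson \cite{KNPS}. Lemma \ref{exist} follows the pattern of Simpson's existence theorems \cite{Si}. The theorems on harmonic maps that we use without proof are stated in Lemma \ref{harm}.

The remainder is organized in the following way. After some background material, we establish the existence and local structure of harmonic norms in \S\ref{s:harm}. The uniform estimate at stationary points is proved in \S\ref{s:uniform} and the main theorem in \S\ref{s:main}. We then give two applications. The first concerns type I approximants, and in the diagonal case it reads
\begin{align}\label{I}
\ord_0(P_1f_1+\cdots+P_mf_m)\leq m\max_j\deg P_j+C.
\end{align}
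The second concerns type II approximants. If $1,f_1,\ldots,f_{m-1}\in\C((1/z))$ are algebraic and linearly independent over $\C(z)$, it gives
\begin{align}\label{II}
\min_j\ord_\infty(Qf_j-P_j)\leq\frac{\deg Q}{m-1}+C.
\end{align}

\section{Background Material}

The letters $C$ and $\delta$ denote large and small positive constants that do not depend on $n$.

Let $k$ be either a field with the trivial absolute value, or $\C((z))$ with $|f|=e^{-\ord f}$. Let $V$ be a $k$-vector space of dimension $m$, and $\N$ the set of ultrametric norms on $V$. A basis $e_1,\ldots,e_m$ \emph{splits} a norm, with \emph{weights} $\varphi_i$, if $\|\sum x_ie_i\|=\max|x_i|e^{\varphi_i}$. Equivalently, the coordinate projections have operator norm at most one. Any two norms are split by a common basis. The norms split by a given basis form an \emph{apartment}, which the weights identify with Euclidean $\mathbb R^m$. This makes $\N$ a complete CAT(0) space and a Euclidean building \cite{GI,Pa,BE}. We write $d$ for its distance. If two bases split the same norm and their coordinates are related by $x'=gx$, then
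\begin{align}\label{trans}
|g_{ij}|e^{\varphi_i'-\varphi_j}\leq1,
\end{align}
and expanding $\det g$ shows that equality holds along some permutation.

A norm on $V$ induces norms on $V^*$ and $\Lambda^pV$. For $a,b\in\N$ put
\begin{align*}
\sigma_p(a,b)=\sup_{0\neq\omega\in\Lambda^pV}\log\frac{\|\omega\|_b}{\|\omega\|_a}.
\end{align*}
In a common splitting basis this is the sum of the $p$ largest of the numbers $\log(\|e_i\|_b/\|e_i\|_a)$. It is Lipschitz on $\N\times\N$. It is also convex, because the midpoint of $a_0$ and $a_1$ is the largest norm below $\sqrt{a_0a_1}$, and exterior powers preserve midpoints.

Let $\Sigma$ be a Riemann surface with a representation $\pi_1(\Sigma)\to GL(V)$. A \emph{section} is an equivariant map from the universal cover of $\Sigma$ to $\N$. It is \emph{harmonic} if it locally minimizes the Korevaar--Schoen energy $E$. A map into one apartment is harmonic exactly when its weights are harmonic functions.

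\begin{lemma}\label{harm} The following statements hold.
\begin{enumerate}
\item[(a)] \cite{KS} Energy is convex under geodesic interpolation. On a compact surface with smooth nonempty boundary, for each section $v$ of finite energy there is a unique minimizer $\hat v$ with the same boundary values, and $E(v)-E(\hat v)\geq\frac12\int|\nabla d(v,\hat v)|^2$.
\item[(b)] \cite{KS} A harmonic map on the unit disc is Lipschitz on the disc of radius $1/2$, with constant at most an absolute multiple of the diameter of its image.
\item[(c)] \cite{Fu,LS} A Lipschitz convex function of a harmonic map, or of a pair of harmonic maps, is subharmonic.
\item[(d)] \cite{BDM} For a harmonic map from a surface to a Euclidean building, not necessarily locally finite, the points having no neighborhood that is mapped into one apartment form a closed set of Hausdorff dimension zero.
\end{enumerate}
\end{lemma}

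For locally finite buildings, (d) is the theorem of Gromov and Schoen \cite{GS}. By (a), and (c) applied to $d$, a harmonic section minimizes energy among all its compactly supported variations.

We also use Hermitian metrics $h$ on holomorphic vector bundles. On an annulus, derivatives and area refer to the coordinates $t=-\log|z|$ and $\theta=\arg z$. The curvature $\Theta_h$ is normalized so that $e^\chi h$ has curvature $\Theta_h-\frac14\Delta\chi$. The \emph{total curvature} $\int|\Theta_h|$ is conformally invariant. If $\Theta_h\leq0$, then $\log h(s,s)$ is subharmonic for every holomorphic section $s$.

Our metrics are obtained by averaging local ones with a partition of unity. A holomorphic frame that is orthogonal, with lengths $e^{\psi_i}$ and $\psi_i$ harmonic, becomes orthonormal after multiplication by $e^{-H_i}$, where $H_i$ is holomorphic and $\re H_i=\psi_i$. If the transition matrices between such orthonormal frames are bounded, Cauchy's estimates bound the curvature of the average in terms of that bound and the cover. If the local metrics agree up to a relative error $\eta$ in $C^2$, averaging adds only $O(\eta)$ to the curvature.

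\begin{lemma}\label{carleman}
Suppose that on a cylinder of length $T\geq1$ we have $\int|\Theta_h|\leq C$ and $|\Theta_h|\leq e^{CT}$. Then $\|s\|_{L^2}\leq e^{C'T}\|\dbar s\|_{L^2}$ for all smooth compactly supported sections $s$, where $C'$ depends only on $C$.
\end{lemma}

\pf Solve $\frac14\Delta\chi=|\Theta_h|+1/T$ by convolution with the fundamental solution of the infinite cylinder. That kernel grows linearly and has a logarithmic singularity, so $|\chi|=O(T)$. The metric $e^\chi h$ has curvature $\Theta\leq-1/T$. In this metric, integration by parts gives $\int|\dbar s|^2\geq-\int\langle\Theta s,s\rangle\geq T^{-1}\int|s|^2$. \mqed

\section{Theory of Harmonic Norms}\label{s:harm}

In this section $\Sigma$ is a compact Riemann surface with a finite, nonempty set of punctures. At each puncture we fix a local coordinate $z$. We write $\Sigma_t$ for the complement of the discs $|z|<e^{-t}$. We also fix a norm $o$ with values in $|k|$, and use it to measure the distance between lines in $\Lambda^pV$. This distance is ultrametric.

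\begin{lemma}\label{exist}
Let $w_0$ be a locally Lipschitz section that is harmonic near the punctures. Assume that $\log\|e_1\wedge\cdots\wedge e_m\|_{w_0}$ is harmonic everywhere. Then at least one of the following holds.
\begin{enumerate}
\item[(i)] There is a harmonic section at bounded distance from $w_0$.
\item[(ii)] There are $0<p<m$ and decomposable $\omega_j\in\Lambda^pV$, with $\|\omega_j\|_o=1$, having two properties. For each monodromy matrix $\gamma$, the distance between the lines of $\omega_j$ and $\gamma\omega_j$ tends to zero. The functions $\log\|\omega_j\|_{w_0}$ converge locally uniformly on the universal cover to a function $\psi$ such that
\begin{align}\label{flux}
\sum_{\mathrm{punctures}}\int_0^{2\pi}\psi(t,\theta)\,d\theta\quad\mbox{is bounded above as }t\to\infty.
\end{align}
\end{enumerate}
\end{lemma}

\pf Choose $t_0$ so that $w_0$ is harmonic outside $\Sigma_{t_0-1}$. Let $w_j$ be harmonic in $\Sigma_j$ and equal to $w_0$ elsewhere. The logarithm of the norm on $\Lambda^mV$ is an affine function on $\N$, so it is the same for $w_j$ and $w_0$. Hence the functions $\sigma_p(w_j,w_0)$ are nonnegative, and $\sigma_1(w_j,w_0)$ is comparable to $d(w_j,w_0)$. They are subharmonic in $\Sigma_j\setminus\Sigma_{t_0-1}$ and vanish on $\partial\Sigma_j$. In particular, $M_j=\sup\sigma_1(w_j,w_0)$ is attained in $\Sigma_{t_0}$.

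Suppose first that $M_j$ is bounded along a subsequence, to which we pass. The $w_j$ are then locally uniformly Lipschitz. For sections equal to $w_0$ off a compact set, let $J$ be the energy minus that of $w_0$. Then $J(w_j)$ decreases to $\inf J$. This infimum is finite: changing $w_j$ to $w_0$ on $\Sigma_{t_0}$, with an interpolation on a collar, alters $J$ by a bounded amount and makes it nonnegative.

The $L^2$ sections, for a smooth finite measure on $\Sigma$, form a complete CAT(0) space. The closed convex hulls of the tails of $(w_j)$ are nested and bounded, so they have a common point $w$. Interpolation preserves Lipschitz bounds, the bound on the distance to $w_0$, and upper bounds on $J$. Thus $w$ is at bounded distance from $w_0$, and it is the locally uniform limit of a minimizing sequence $v_j$ for $J$. On a small disc, $d(v_j,\hat v_j)\to0$ in $L^2$ by Lemma \ref{harm}(a), and $\hat v_j\to\hat w$ by the maximum principle. So $w=\hat w$, which proves (i).

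Suppose now that $M_j\to\infty$. The functions $\sigma_p(w_j,o)/M_j$ are subharmonic and locally uniformly Lipschitz. On compact sets they differ from $\sigma_p(w_j,w_0)/M_j$ by $O(1/M_j)$. Along a subsequence they therefore converge to bounded subharmonic functions on $\Sigma$, which must be constant. The constant is $1$ for $p=1$ and $0$ for $p=m$.

At a point $\zeta$, split $w_j(\zeta)$ by an $o$-orthonormal basis, with $\|e_i\|_{w_j}=e^{-\lambda_i}$ and $\lambda_1\geq\cdots\geq\lambda_m$. We have shown that there is a $p$ with $\lambda_p-\lambda_{p+1}\geq2\delta M_j$ on any given compact set, once $j$ is large. Put $\omega_j(\zeta)=e_1\wedge\cdots\wedge e_p$. An $o$-unit vector of $\Lambda^pV$ whose $w_j(\zeta)$-norm is within a factor $e^{\delta M_j}$ of the minimum lies within $e^{-\delta M_j}$ of the line of $\omega_j(\zeta)$. By continuity and the ultrametric inequality, this line is constant up to $e^{-\delta M_j}$ on connected compact sets. Let $\omega_j$ be its generator at a base point. Each $\gamma$ changes $o$ by a bounded factor, so the same observation shows that the lines of $\gamma\omega_j$ and $\omega_j$ approach each other.

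Put $\psi_j=\log\|\omega_j\|_{w_0}$. On a compact set and for large $j$, the gap gives
\begin{align*}
\sigma_p(w_j,w_0)=\sigma_p(w_j,o)+\psi_j,
\end{align*}
and deck transformations change $\psi_j$ only by constants. For $t\geq t_0$, define the flux of a function $F$ as $\sum\int_0^{2\pi}(F(t+1,\theta)-F(t,\theta))\,d\theta$, summed over the punctures. It is the pairing of $\Delta F$ with a nonnegative cutoff, so the flux of $\sigma_p(w_j,o)$ is nonnegative. The circular means of $\sigma_p(w_j,w_0)$ are convex and nonnegative and vanish at $t=j$, so its flux is nonpositive. Hence the flux of $\psi_j$ is nonpositive. The $\psi_j$ are locally uniformly bounded and Lipschitz, and any limit $\psi$ satisfies \eqref{flux}. \mqed

Next we show that finitely many bases suffice to split a harmonic section.

\begin{lemma}\label{path}
Let $a(\tau)$ be a family of norms on $[0,T]$ or $[0,\infty)$. Let $\varphi_1,\ldots,\varphi_m$ be continuous functions, each difference of which is constant or strictly monotone. Assume that locally in $\tau$ one basis splits $a(\tau)$, with weights $\varphi_i(\tau)$ up to additive constants. Then one basis splits all the $a(\tau)$. On $[0,T]$, any basis that splits $a(0)$ and $a(T)$ has this property.
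\end{lemma}

\pf Order the indices so that each $\varphi_1-\varphi_i$ is nondecreasing. For $x\in V$, the function $\log\|x\|-\varphi_1$ is locally a maximum of constants and strictly decreasing functions. If it is constant on an interval, it therefore stays constant afterwards. Dually, for $\ell\in V^*$, if $\log\|\ell\|+\varphi_1$ is constant on an interval, it is constant at all earlier times.

Let $x$ be the first vector of the local basis at $0$. Then $\log\|x\|-\varphi_1$ is constant. So near any time, one coordinate of $x$ of weight $\varphi_1$ attains $\|x\|$, and $x$ can replace the corresponding basis vector. Doing this near $T$ gives a functional $\ell$ with $\ell(x)=1$ and $\|\ell\|\|x\|\leq1$ near $T$, hence on all of $[0,T]$. As $T$ increases, the sets of such functionals are nested cosets of submodules of a finitely generated module over the valuation ring of $k$. Such a module is linearly compact, so on $[0,\infty)$ too one $\ell$ serves for all times. The decomposition $V=kx\oplus\ker\ell$ is orthogonal for every $a(\tau)$. The norms on $\ker\ell\cong V/kx$ satisfy the hypothesis with $\varphi_2,\ldots,\varphi_m$. Induction gives a common basis, with weights $\varphi_i$ up to constants.

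In this basis an endomorphism $P$ has norm $\max|P_{ij}|\,\|e_i\|/\|e_j\|$, a maximum of monotone functions. If it is at most one at $0$ and $T$, it is at most one in between. Applying this to coordinate projections proves the last claim. \mqed

\begin{proposition}\label{atlas}
Let $w$ be a harmonic section whose Lipschitz constant grows at most like a power of $1/|z|$ at the punctures. There is a finite set $Z$, containing the punctures, whose complement is covered by finitely many discs and sectors with vertex in $Z$, on each of which one basis splits $w$. On a sector the weights have the form
\begin{align*}
\re\left(\alpha+\kappa\log z+\Psi(z)\right),
\end{align*}
where $\Psi$ is a convergent Puiseux series with no constant term. If the vertex is not a puncture, then $\kappa=0$ and $\Psi$ contains only positive powers.
\end{proposition}

\pf Off the singular set of Lemma \ref{harm}(d), the local weights are harmonic. By \eqref{trans} and the maximum principle, the holomorphic forms $2\partial\varphi_i$ are independent of the basis up to order. Their elementary symmetric functions are single-valued on $\Sigma$ and locally bounded. They extend holomorphically across the singular set, which has zero length, and meromorphically across the punctures. So the forms $2\partial\varphi_i$ are the roots of an algebraic equation. Let $Z$ consist of the punctures and the points where the number of distinct roots drops.

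Near a point outside $Z$, any two roots are identical or nowhere equal. Choose a direction on which the real part of every nonzero difference of roots does not vanish. Choose nonsingular points $A$ and $B$ on either side of the point, nearly in this direction. For almost every $P$ close to the point, the broken segment $APB$ avoids the singular set and satisfies the hypothesis of Lemma \ref{path}. A basis that splits $w(A)$ and $w(B)$ therefore splits $w(P)$ for these $P$, and by continuity for all nearby $P$. Thus all singular points lie in $Z$.

At a point of $Z$ the roots are Puiseux series, which gives the stated form of the weights. It remains to find one basis on a narrow sector around a given direction $\theta_0$. Each nonzero difference of roots is $bz^\nu(1+o(1))\,d\log z$ with $b\neq0$. Choose a nonreal $\xi$ with $\re(be^{i\nu\theta_0}\xi)\neq0$ for all these differences. If the sector is narrow and small, Lemma \ref{path} applies to the segments that cross it with direction $\xi$ in the $\log z$-plane. It is therefore enough to split $w$ on both bounding rays by one basis.

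On each ray the weights are Puiseux series in $|z|$ plus multiples of $\log|z|$. Their differences are eventually constant or strictly monotone, so Lemma \ref{path} gives bases $e$ and $e'$ for the two rays. Parametrize both rays by $|z|$, let $\varphi_i$ and $\varphi_j'$ be the weights, and write $e_j'=\sum_ig_{ij}e_i$. One of the functions $|g_{ij}|e^{\varphi_i-\varphi_j'}$ is the largest for all small $|z|$, say that with $i=j=1$. Replace $e_1$ by $e_1'$, and $e_j'$ by $e_j'-(g_{1j}/g_{11})e_1'$ for $j>1$. By maximality both bases still split their norms. They now share the first vector, and their remaining vectors span the same subspace. Induction finishes the proof. \mqed

\section{Uniform Estimates at Stationary Points}\label{s:uniform}

We now pass from ultrametric norms to Hermitian ones. The local situation is described by the following definition.

\begin{definition}\label{data}
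A set of \emph{Stokes data} consists of
\begin{itemize}
\item a cyclic cover of a small punctured disc by sectors, in which only neighbors overlap,
\item weights $\varphi_i=c_i\log|z|+\re\Phi_i(z)$, $1\leq i\leq m$, with $\Phi_i$ holomorphic and $c_i,\Phi_i(0)$ real, and
\item on each overlap, an invertible matrix $g$ of functions meromorphic at $0$.
\end{itemize}
Put $q_{ij}=\ord(\Phi_i-\Phi_j)$ if $c_i=c_j$, and $q_{ij}=0$ otherwise. On each overlap we require that $|\varphi_i-\varphi_j|\geq\delta|z|^{q_{ij}}$ when $q_{ij}<\infty$, and that $\varphi_i\leq\varphi_j$ whenever $g_{ij}\not\equiv0$. The data are \emph{pure of level} $q\geq1$ if $\varphi_i=\re b_iz^q$ for all $i$.
\end{definition}

The matrices $g$ glue the trivial bundles on the sectors into a holomorphic bundle. If a section $s$ has coordinates $x_i$ in a sector, we put
\begin{align*}
|s|_n^2=\sum_i|x_i(z)|^2e^{2n\varphi_i(z)}.
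\end{align*}
On an overlap the two expressions agree up to a factor $|z|^{-C}$, and we use their sum. We say that $\dbar$ is \emph{well conditioned} on annuli $\mathcal A_n$ if, for all large $n$ and all smooth $s$ with compact support in $\mathcal A_n$,
\begin{align}\label{cond}
\int|s|_n^2\leq n^C\int|\dbar s|_n^2.
\end{align}
Changing the metric by a factor $n^C$ does not affect this property. It also suffices to verify it after a ramified pullback $z\mapsto z^N$, and we make such pullbacks freely. They allow us to use the field of convergent Puiseux series, which is algebraically closed.

\subsection{Direct Estimates}

A long cylinder with bounded transition matrices may carry total curvature proportional to its length. The next two lemmas describe cases where this can be avoided.

\begin{lemma}\label{neck}
Cover the cylinder $0\leq t\leq T$ by fixed sectors, and put $D=\min(t,T-t)$. Suppose that each transition matrix $G$ is holomorphic, that $|G^{\pm1}|\leq C$, and that $|G-G_0|\leq Ce^{-\delta D}$ for a constant matrix $G_0$. Then the averaged metric can be modified in $D\geq1$, by a factor at most $e^{C'T}$, so that its curvature and its total curvature are at most $C'$. The constant $C'$ depends only on $C$, $\delta$, $m$ and the sectors.
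\end{lemma}

\pf We may assume that $T$ is large, so that the matrices $G_0^{\pm1}$ are bounded. After bounded constant changes of frame, all $G_0$ equal $I$ except the one that joins $\theta=2\pi$ to $\theta=0$. By a unitary conjugation that one is upper triangular, with diagonal entries $\gamma_j$. Smooth the corner of $D$, and in each sector use the metric
\begin{align*}
\sum_j|x_j|^2\,|\gamma_j|^{\theta/\pi}e^{2j\eta D},\qquad\eta=\frac{\delta}{2m}.
\end{align*}
Its curvature is $O(|D''|)$. The first factor compensates for the diagonal, and the second makes the entries above the diagonal $O(e^{-\eta D})$. So the local metrics agree on overlaps up to $O(e^{-\eta D})$ in $C^2$, and their average has bounded total curvature. On $1\leq D\leq2$ we interpolate with the original metric. \mqed

Given Stokes data, we may also regard the matrices $g$ as constant elements of $GL_m(k)$, with $k=\C((z))$. They then define a flat $k$-bundle over $\C\setminus\{0\}$. We call the coordinate on this base $\zeta$, to distinguish it from the variable of the field.

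\begin{lemma}\label{flat}
Suppose that all the weights vanish. After a ramified pullback, the following hold.
\begin{enumerate}
\item[(a)] There are flat metrics on the sectors, within a factor $|z|^{-C}$ of $|\cdot|_n^2$, that agree on overlaps up to $O(|z|)$ in $C^2$. For small fixed $\rho$ and any $A>0$, $\dbar$ is well conditioned on $n^{-A}<|z|<\rho$.
\item[(b)] The flat $k$-bundle has a harmonic section that depends only on $\arg\zeta$.
\end{enumerate}
\end{lemma}

\pf By meromorphic changes of frame, make all transition matrices equal to $I$ except the last. After a pullback the last one can be made triangular, with diagonal entries $\gamma_jz^{l_j}(1+O(z))$. Conjugating by powers of $z$ makes its other entries vanish to as high an order as we wish. For (a), take the metrics $\sum|x_j|^2|\gamma_jz^{l_j}|^{\theta/\pi}$, which are flat because $\theta\log|z|$ is harmonic, and apply Lemma \ref{carleman}. For (b), take the weights $-l_j\theta/2\pi$. \mqed

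\subsection{Failure of Direct Estimates}

Consider pure data of level $q$. In orthonormal frames the transition matrices have entries $g_{ij}(z)e^{n(b_i-b_j)z^q}$. If $g$ and $g^{-1}$ are holomorphic at $0$, the scaling $z=n^{-1/q}\zeta$ of \cite{OT} makes these entries uniformly smooth, and Lemma \ref{neck} applies on either side of $|\zeta|=1$. But an entry such as $z^{-1}e^{-nz^q}$ has size $n^{1/q}$ at this scale, and it becomes small only when $n|z|^q$ is of order $\log n$. We therefore define $r$, $\Lambda$ and $\zeta$ by
\begin{align}\label{scale}
nr^q=\log(1/r)=\Lambda,\qquad z=r\zeta.
\end{align}
Then $\Lambda\sim q^{-1}\log n$, and an entry has size about $\exp\Lambda(-\ord g_{ij}+\re(b_i-b_j)\zeta^q)$. This is a new steepest descent problem with large parameter $\Lambda$. Its phases are supplied by a harmonic norm over $\C((z))$.

\subsection{Extension to Indirect Estimates}

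\begin{proposition}\label{pure}
For pure data of level $q$, $\dbar$ is well conditioned on $n^{-5/(4q)}<|z|<n^{-3/(4q)}$.
\end{proposition}

\pf We use induction on $m$, and the notation \eqref{scale}. The annulus has length $O(\Lambda)$, and $|z|\leq e^{-\Lambda/2}$ on it.

\emph{Step 1: a model section.} Let $k=\C((z))$. In the $a$th sector, let $w^a(\zeta)$ be the norm split by the coordinate basis with weights $\re b_i\zeta^q$. Each $g$ is block triangular, with blocks indexed by the distinct values $b$ among the $b_i$. Apply Lemma \ref{flat}(b) to the diagonal blocks belonging to each $b$, multiply by $e^{\re b\zeta^q}$, and take the direct sum. For large $|\zeta|$ the off-diagonal blocks have operator norm less than one. So these norms agree on overlaps and define a harmonic section near $\infty$. Near $0$, apply Lemma \ref{flat}(b) to the matrices $g$ themselves. Join the two sections by geodesic interpolation.

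The logarithm of the resulting norm on $\Lambda^mV$ is the sum of $\re\sum b_i\zeta^q$, a multiple of $\theta$, and a bounded single-valued function that is harmonic near $0$ and $\infty$. We remove the last term by a scalar factor. This gives a section $w_0$ to which Lemma \ref{exist} applies. On the $a$th sector it is at bounded distance from $w^a$.

\emph{Step 2: alternative (ii).} Pass to a subsequence such that each Pl\"ucker coordinate of $\omega_j$, in each sector, either tends to zero or stays bounded away from zero. Put $b_I=\sum_{i\in I}b_i$. Near $\infty$ we have $\psi=\psi_\infty+O(1)$, where in each sector $\psi_\infty$ is the maximum of $\re b_I\zeta^q$ over the coordinates of the second kind. The function $\psi_\infty$ is single-valued and homogeneous of degree $q$. Since $\psi$ is bounded near $0$ for $0\leq\theta\leq2\pi$, \eqref{flux} shows that the circular means of $\psi_\infty$ are nonpositive.

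Consider the homogeneous polynomial equations stating that $\omega$ is decomposable, that its line is invariant under monodromy, and that its coordinates of the first kind vanish. The unit vectors $\omega_j$ satisfy them with errors tending to zero. By the Nullstellensatz they have a solution $\omega\neq0$ in convergent Puiseux series. Indeed, otherwise a power of every coordinate would lie in the ideal they generate, forcing $\omega_j\to0$. After a pullback, $\omega$ defines a subbundle $W$ of rank $p$.

The function $\max\{\re b_I\zeta^q:\omega_I\neq0\}$ is single-valued, subharmonic, homogeneous of degree $q$, and at most $\psi_\infty$. Its circular mean is a nonpositive multiple of $|\zeta|^q$, so the function is harmonic. Hence a single $I$ attains the maximum throughout each sector. For $i\in I$, replace $e_i$ by the vector of $W$ of the form $e_i+\sum_{j\notin I}a_{ji}e_j$. The $a_{ji}$ are ratios of Pl\"ucker coordinates, so $a_{ji}\neq0$ implies $\re b_jz^q\leq\re b_iz^q$ on the sector. This change of frame alters $|\cdot|_n$ by a factor at most $|z|^{-C}$, and it exhibits $W$ and the quotient bundle as pure data of smaller rank.

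By induction, \eqref{cond} holds for both. Let $s''$ be the image of $s$ in the quotient, and lift it to a section $\tilde s$ using the new frames and a partition of unity. Then $\tilde s$ and $\dbar\tilde s$ have $L^2$ norms at most $n^C\|\dbar s\|$. Applying \eqref{cond} in $W$ to $s-\tilde s$ proves \eqref{cond} for $s$.

\emph{Step 3: alternative (i).} Let $w$ be harmonic and at bounded distance from $w_0$. By Lemma \ref{harm}(b), Proposition \ref{atlas} applies to it. We arrange that each chart lies in one of the original sectors, and write $\phi_i$ for the weights of $w$. Truncate the coordinates of the new basis vectors at a high power of $z$. Since $w$ is at bounded distance from $w^a$, each vector changes by strictly less than its own $w$-norm throughout the chart. So the truncated bases still split $w$. They consist of Laurent polynomials, and thus define holomorphic frames of our bundle.

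On a sector at $0$ or $\infty$, comparison with $w^a$ shows that
\begin{align*}
\phi_i=\alpha_i+\beta_i\theta+\re\Psi_i(\zeta),\qquad\alpha_i,\beta_i\in\mathbb R.
\end{align*}
At $0$ the series $\Psi_i$ contains only positive powers. At $\infty$ it is one of the terms $b_j\zeta^q$ plus negative powers. We declare each frame orthogonal with lengths $e^{\psi_i}$, where
\begin{align*}
\psi_i=\begin{cases}\Lambda\re\Psi_i+(\alpha_i+\beta_i\theta)\log(1/|z|)&\mbox{on the sectors at $0$ and $\infty$},\\ \Lambda\phi_i&\mbox{on the other charts.}\end{cases}
\end{align*}
These functions are harmonic. The difference $\psi_i-\Lambda\phi_i$ is bounded on compact subsets of $\C\setminus\{0\}$, and is $O(\Lambda)$ on the whole annulus. For a fixed convergent series $f\neq0$, $|f(z)|$ is comparable to $|z|^{\ord f}$. It follows that the local metrics are within a factor $e^{C\Lambda}\leq n^{C'}$ of $|\cdot|_n^2$. It also follows, by \eqref{trans}, that the transition matrices $G$ between the orthonormalized frames are bounded uniformly in $n$ on compact subsets of $\C\setminus\{0\}$. So the averaged metric has bounded curvature outside fixed neighborhoods of the points of $Z$.

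\emph{Step 4: scaling at the points of $Z$.} Let $y$ be the local coordinate $\zeta-\zeta_0$, $\zeta$ or $1/\zeta$ at such a point. At a finite $\zeta_0\neq0$ we write $\phi_i=\alpha_i+\re\Psi_i(y)$ and put $\beta_i=0$. Shrink the sectors so that only neighbors overlap, in thin sectors around generic directions. For a nonzero entry $\tilde g_{ij}$ of the matrix relating two neighboring bases, \eqref{trans} reads
\begin{align*}
\re\Xi\leq\kappa(\theta),\qquad\Xi=\Psi_i'-\Psi_j,\quad\kappa(\theta)=\ord\tilde g_{ij}-(\alpha_i'-\alpha_j)-(\beta_i'-\beta_j)\theta.
\end{align*}
There are three cases, for $|y|$ less than a small constant.
\begin{itemize}
\item The series $\Xi$ has a term in $\zeta^q$ at $\infty$. Then $\re\Xi\leq-\delta|\zeta|^q$, and $G_{ij}=O(e^{-\Lambda})$.
\item We have $\Xi\to0$ and $\kappa\not\equiv0$. Then $\kappa\geq\delta$ on the overlap, and $G_{ij}=O(|z|^\kappa e^{\Lambda\re\Xi})=O(e^{-\delta'\Lambda})$.
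\item We have $\Xi\to0$ and $\kappa\equiv0$. Then
\begin{align*}
G_{ij}=\left(A+O(|y|+e^{-\Lambda/2})\right)e^{\Lambda\Xi},
\end{align*}
where $A$ is independent of $y$ and bounded in $n$. Either $\Xi\equiv0$, or $\Xi$ vanishes to some order $\nu>0$ and $\re\Xi\leq-\delta|y|^\nu$.
\end{itemize}
In the last case the relevant scale is $|y|=\Lambda^{-1/\nu}$. Outside this circle $e^{\Lambda\Xi}=O((\Lambda|y|^\nu)^{-1})$, and inside it $e^{\Lambda\Xi}=1+O(\Lambda|y|^\nu)$. Cut the neighborhood along these finitely many circles. Each resulting cylinder has length $O(\Lambda)$ and satisfies the hypothesis of Lemma \ref{neck}, with constants independent of $n$. We modify the metric there accordingly.

At $0$ and $\infty$ we continue to the boundary of the annulus. At $\zeta_0\neq0$ we stop at $|y|=\Lambda^{-1/\nu_0}$, where $\nu_0>0$ is at most the least exponent in any $\Psi_i$. On the disc of twice this radius all $\Lambda\Psi_i$ are bounded, and all the bases split $w(\zeta_0)$. So the frame $e^{-\Lambda\alpha_i}e_i$ of any one sector extends to this disc, with bounded transition matrices to the other frames. We add it as a chart. After rescaling the disc to unit size, we see that it contributes bounded total curvature.

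We have constructed a metric within a factor $n^C$ of $|\cdot|_n^2$, with bounded total curvature and with $|\Theta|\leq\Lambda^C$. Lemma \ref{carleman} gives \eqref{cond}. \mqed

We now combine the scales. The losses $n^C$ occur over cylinders of length proportional to $\log n$, so each one changes the rate of growth of a holomorphic section by only a bounded amount.

\begin{theorem}\label{doubling}
Take Stokes data for which the cyclic product of the transition matrices is $I$, and fix $C_0$. For every sufficiently small $\rho>0$ there are $C$ and $\delta$ with the following property. If $n$ is large and $s$ is holomorphic on $0<|z|\leq\rho$, with $|s|_n=O(|z|^{-C_0})$ as $z\to0$, then
\begin{align}\label{double}
\int_{|z|=\rho'}|s|_n^2\,d\theta\leq C(\rho')^{-C}\int_{|z|=\rho}|s|_n^2\,d\theta,\qquad n^{-\delta}\leq\rho'\leq\rho.
\end{align}
The implied constant in the hypothesis may depend on $n$ and $s$.
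\end{theorem}

\pf First we show that for each $\tau>0$ there is $\eta>0$ such that $\dbar$ is well conditioned on $n^{-\tau-\eta}<|z|<n^{-\tau+\eta}$. Call $i$ and $j$ equivalent if $\tau q_{ij}\geq1$. Each $g$ is block triangular with respect to the equivalence classes. Let $g_0$ be its block diagonal part. For small $\eta$, the matrix $g_0^{-1}g-I$ has norm $O(\exp(-n^\delta))$ on the annulus, measured in $|\cdot|_n$. Interpolating between $I$ and $g_0^{-1}g$ across each overlap identifies our bundle smoothly with the one glued by the $g_0$. This changes $\dbar$ by less than any power of $1/n$. So it suffices to treat each block.

Within a block we may subtract one weight $\varphi_l$ from all the weights, by multiplying sections by $z^{\lfloor nc_l\rfloor}e^{n\Phi_l}$. Terms of order greater than $1/\tau$ in the remaining weights change the norm by a bounded factor. What is left is either pure of level $1/\tau$ or has zero weights. Proposition \ref{pure} or Lemma \ref{flat}(a) proves the claim.

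Next let $I(\tau)$ be the $L^2$ norm of $s$ over $\tau\log n\leq t\leq\tau\log n+1$. We consider the inequality
\begin{align}\label{step}
I(\tau')\leq n^CI(\tau)
\end{align}
for fixed $\tau<\tau'$, and begin with $\tau\geq1$. For $|z|\leq1/n$ we may replace each $\varphi_i$ by $c_i\log|z|+\Phi_i(0)$. The order of these functions does not depend on $\theta$, and every $g$ is triangular for it. So at the cost of a factor $|z|^{-C}$ we may use the frame of one sector on the whole disc. Its coordinates $x_i$ are single-valued, by the assumption on the cyclic product. The functions $|z|^{C+nc_i}|x_i|$ are bounded and logarithmically subharmonic, so their mean squares increase with $|z|$. This gives \eqref{step} for $\tau\geq1$.

Suppose that $\tau_1<\tau_2<\tau_3$ lie in an open interval on which $\dbar$ is well conditioned. Applying \eqref{cond} to $z^Ns$ times a cutoff gives
\begin{align*}
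n^{-N\tau_2}I(\tau_2)\leq C_Nn^C\left(n^{-N\tau_1}I(\tau_1)+n^{-N\tau_3}I(\tau_3)\right),
\end{align*}
where the exponent $C$ is independent of $N$. If \eqref{step} holds for $(\tau_2,\tau_3)$, a large fixed $N$ lets us absorb the last term. Then \eqref{step} holds for $(\tau_1,\tau_2)$. Fix $0<\tau_*<1$ with $\tau_*q_{ij}\leq1/2$ for all finite $q_{ij}$. Finitely many of our intervals cover $[\tau_*/2,2]$. Using a fine partition, we obtain \eqref{step} for some pair $0<\tau<\tau'<\tau_*$.

Finally consider $n^{-\tau_*}\leq|z|\leq\rho$, and group the indices with identical weights. After a pullback, give each block the local metrics of Lemma \ref{flat}(a), multiplied by $e^{2n\varphi_i}$. The entries between different blocks have weighted size $O(n^C\exp(-\delta\sqrt n))$. So the averaged metric has curvature $O(|z|)$. Multiplying it by $e^{C|z|}$ gives a metric $h$ with $\Theta_h\leq0$, within a factor $|z|^{-C}$ of $|\cdot|_n^2$. The function
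\begin{align*}
F(t)=\log\int_0^{2\pi}h(s,s)\,d\theta
\end{align*}
is then convex. By \eqref{step}, it has a chord of slope at most $C$ whose endpoints exceed $\tau\log n$. Hence $F'\leq C$ for $t\leq\tau\log n$, which is \eqref{double}. \mqed

\section{The Parametric Subspace Theorem}\label{s:main}

Let $X$ be a compact Riemann surface with function field $K$. We identify a point of $X$ with its valuation $v$. Let $S\subset X$ be finite and nonempty, and extend each $v\in S$ to an algebraic closure $\bar K$. For $v\in S$, take linearly independent linear forms $L_{v,1},\ldots,L_{v,m}$ in $m$ variables over $\bar K$, and real weights $c_{v,1},\ldots,c_{v,m}$. For $0\neq x\in K^m$ and real $n\geq0$, define
\begin{align}\label{deg}
\deg_n(x)=\sum_{v\in S}\min_i\left(v(L_{v,i}(x))+nc_{v,i}\right)+\sum_{v\notin S}\min_iv(x_i).
\end{align}
This is the negative of the logarithmic twisted height. It does not change when $x$ is multiplied by an element of $K^*$.

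\begin{theorem}\label{main}
If $\sum_{v,i}c_{v,i}=0$, there are a proper subspace $V_0\subset K^m$ and a constant $C$ such that
\begin{align*}
\deg_n(x)\leq C\qquad\mbox{for all }n\geq0\mbox{ and all }x\in K^m\setminus V_0.
\end{align*}
\end{theorem}

\pf \emph{Step 1: reduction to forms over $K$.} Let $K'/K$ be a finite Galois extension containing all the coefficients. Each place of $K'$ over $v\in S$ has the form $e\cdot v\circ\sigma$, where $\sigma$ is in the Galois group and $e$ is the ramification index. Assign to it the forms $\sigma^{-1}L_{v,i}$ and the weights $ec_{v,i}$. On $K^m$ this multiplies $\deg_n$ by $[K':K]$. A proper subspace of $(K')^m$ meets $K^m$ in a proper subspace. So we may assume $K'=K$.

\emph{Step 2: reduction to the stable case.} Put $V=K^m$. Let $W$ be a subspace and $\omega$ a generator of its top exterior power. Let $c_v(W)$ be the least value of $\sum_{i\in I}c_{v,i}$ over the nonzero Pl\"ucker coordinates $\omega_I$ with respect to the $L_{v,i}$. It is the sum of the jumps of the filtration induced on $W$ by the subspaces
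\begin{align*}
\{x:L_{v,i}(x)=0\mbox{ whenever }c_{v,i}<\tau\},\qquad\tau\in\mathbb R.
\end{align*}
Put $c(W)=\sum_vc_v(W)$. Among the proper subspaces minimizing $\mu=(c(V)-c(V_0))/\dim(V/V_0)$, choose $V_0$ of largest dimension. Comparison with the zero subspace shows that $\mu\leq0$.

At each $v\in S$, choose coordinates adapted to both $V_0$ and the filtration. The change of coordinates is triangular, so it alters \eqref{deg} by $O(1)$ uniformly in $n\geq0$. The same is true of a change of the standard basis. Discarding the coordinates along $V_0$ can only increase \eqref{deg}, and so can subtracting $\mu$ from all weights at one place. We may therefore replace $V$ by $V/V_0$ with these new weights. It remains to bound $\deg_n$ on all of $V\setminus\{0\}$ under the assumption
\begin{align}\label{stable}
c(V)=0,\qquad c(W)<0\quad\mbox{for }0\neq W\neq V.
\end{align}

\emph{Step 3: the phases.} Give $K$ the trivial absolute value, and let $\Sigma=X\setminus S$ with trivial monodromy. Choose disjoint coordinate discs $|z|<1$ at the points of $S$. In the disc at $v$, let $u_0$ be the norm split by the coordinates $L_{v,i}$ with weights $c_{v,i}\log|z|$. Elsewhere let $u_0$ be the trivial norm. Since $c(V)=0$, there is a harmonic function on $\Sigma$ with the singularities $\sum_ic_{v,i}\log|z|$. So a bounded scalar factor makes $u_0$ satisfy the hypotheses of Lemma \ref{exist}.

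In alternative (ii) of that lemma, pass to a subsequence on which the integers $p$ and the numbers $c_v(W_j)$ are constant, where $W_j$ is the subspace of $\omega_j$. The sum in \eqref{flux} is then $-2\pi c(W_j)t+O(1)$, which contradicts \eqref{stable}. Hence there is a harmonic map $u$ at bounded distance from $u_0$.

Proposition \ref{atlas} gives finitely many charts, each with a basis of $V$ over $K$ and harmonic weights $\varphi_i$. Enlarge $Z$ to include the poles of these basis matrices and of their inverses. The bases are then holomorphic frames on $X\setminus Z$. In each chart put $|s|_n^2=\sum|x_i|^2e^{2n\varphi_i}$. The absolute value is trivial, so \eqref{trans} says that $\varphi_i'\leq\varphi_j$ whenever $g_{ij}\neq0$. Therefore the transition matrices between the orthonormalized frames are locally bounded on $X\setminus Z$, uniformly in $n$.

On an overlap the two lists of weights agree up to order, by \eqref{trans} and the maximum principle. Near a point of $Z$, a ramified pullback therefore makes each weight single-valued. The weights are $O(\log(1/|z|))$, so they have the form $c_i\log|z|+\re\Phi_i$. Choosing thin overlaps in generic directions, we obtain Stokes data. The cyclic product is $I$, because all the frames are bases of $V$.

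\emph{Step 4: conclusion.} For bounded $n$, $\deg_n$ is bounded above, since it differs by $O(1)$ from the negative of the usual height. Suppose that $\deg_n(x_n)\to\infty$ along a sequence $n\to\infty$. Fix $z_*\notin Z$. By the Riemann--Roch theorem, $x_n$ has a nonzero multiple $s_n$ for which every summand in \eqref{deg} is nonnegative and the summand at $z_*$ tends to infinity. So $s_n$ is holomorphic on $X\setminus Z$, and its order of vanishing at $z_*$ tends to infinity. Since $u$ is at bounded distance from $u_0$, we have $|s_n|_n=O(|z|^{-C_0})$ at each point of $Z$, where $C_0$ depends only on the poles of finitely many fixed matrices.

Let $X_0$ be the complement of small open discs around $Z$, and normalize so that $\max_{X_0}|s_n|_n=1$. By Theorem \ref{doubling} and the mean value inequality, $|s_n|_n$ is bounded on every compact subset of $X\setminus Z$. Pass to a subsequence along which the transition matrices, and the coordinates of $s_n$ in the orthonormalized frames, converge locally uniformly. The limit is a holomorphic section of a vector bundle on the connected surface $X\setminus Z$. It is not zero on $X_0$, but it vanishes to infinite order at $z_*$. This is a contradiction. \mqed

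\begin{remark}
The classical theorem has $\varepsilon n+C(\varepsilon)$ on the right-hand side. In the stable case \eqref{stable} the new bound is optimal up to the value of $C$, since the Riemann--Roch theorem gives, for every $n$, a vector $x\neq0$ with $\deg_n(x)\geq-C$.
\end{remark}

\section{Application to Type I Approximants}

We now prove \eqref{I}, together with its extension to any ray of multi-indices.

\begin{theorem}\label{typeI}
Let $f_1,\ldots,f_m\in\C[[z]]$ be algebraic and linearly independent over $\C(z)$, and let $\rho_1,\ldots,\rho_m>0$. There is a constant $C$ such that
\begin{align*}
\ord_0(P_1f_1+\cdots+P_mf_m)\leq(\rho_1+\cdots+\rho_m)n+C
\end{align*}
for all $n\geq0$ and all polynomials $P_j$, not all zero, with $\deg P_j\leq\rho_jn$.
\end{theorem}

\pf We use induction on $m$, the case $m=1$ being clear. Put $\rho=\sum\rho_j$, $K=\C(z)$ and $S=\{0,\infty\}$. At $0$, take the form $\sum f_jx_j$ with weight $-\rho$, and $x_2,\ldots,x_m$ with weight $0$. At $\infty$, take the forms $x_j$ with weights $\rho_j$. If the order in question is $\rho(n+e)$ with $e\geq0$, then $\deg_{n+e}(P)\geq e\min\rho_j$. By Theorem \ref{main}, $e$ is bounded unless $P$ satisfies a fixed nontrivial relation $\sum a_jP_j=0$ with polynomial coefficients. In that case suppose, say, that $a_1\neq0$. Then $P_2,\ldots,P_m$ are not all zero, and
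\begin{align*}
a_1\sum_{j=1}^mP_jf_j=\sum_{j=2}^mP_j(a_1f_j-a_jf_1).
\end{align*}
The induction hypothesis applies to the right-hand side. \mqed

\begin{remark}
The type I problem with multi-index $n_j=\lfloor\rho_jn\rfloor$ asks for $\deg P_j<n_j$ and order at least $\sum n_j-1$. If its solution space has dimension $D$, some nonzero solution has order at least $\sum n_j+D-2$. So $D$ is bounded independently of $n$. For a normal index one has $D=1$.
\end{remark}

\section{Application to Type II Approximants}

Taking equal weights in the next result gives \eqref{II}.

\begin{theorem}\label{typeII}
Let $1,f_1,\ldots,f_{m-1}\in\C((1/z))$ be algebraic and linearly independent over $\C(z)$. Let $\rho_1,\ldots,\rho_{m-1}>0$ have sum $1$. There is a constant $C$ such that
\begin{align*}
\min_j\left(\ord_\infty(Qf_j-P_j)-\rho_j\deg Q\right)\leq C
\end{align*}
for all polynomials $Q\neq0$ and $P_1,\ldots,P_{m-1}$.
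\end{theorem}

\pf Take $S=\{\infty\}$, the form $Q$ with weight $1$, and the forms $Qf_j-P_j$ with weights $-\rho_j$. If the minimum is $e\geq0$, then $\deg_n(Q,P)\geq e/2$ for $n=\deg Q+e/2$. By Theorem \ref{main}, $e$ is bounded unless a fixed nontrivial relation $a_0Q+\sum a_jP_j=0$ holds. In that case
\begin{align*}
Q\left(a_0+\sum a_jf_j\right)=\sum a_j(Qf_j-P_j).
\end{align*}
By linear independence the left-hand side has order at most $C$ at infinity. The right-hand side has order at least $e-C$. So $e$ is again bounded. \mqed

\begin{remark}
Theorems \ref{typeI} and \ref{typeII} hold over every field of characteristic zero. The coefficients of the $f_j$ lie in a finitely generated field, which we embed in $\C$ once and for all. This embedding extends to the coefficients of any given polynomials, and it preserves degrees and orders.
\end{remark}

\end{document}
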